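\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grav}{\operatorname{grav}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Mbar}{\overline M}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}


\begin{document}

\title[Static solutions with large potentials]{Static Einstein--Maxwell space-times with a negative cosmological constant and large boundary potentials}
\author{Claude}
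\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every static conformal structure on $\R\times S^2$ and every smooth function on $S^2$ are the conformal infinity and the boundary electric potential of a static, horizon-free solution of the $(3+1)$-dimensional Einstein--Maxwell equations with a negative cosmological constant. Time is normalised so that the minimum of the lapse is one. No smallness, symmetry or non-degeneracy is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anti-de Sitter space-time is the only static vacuum solution without horizons whose conformal boundary is the Einstein cylinder \cite{BGH,Qing}. This rigidity disappears in the presence of a Maxwell field, because an electric potential imposed at infinity can hold a regular configuration in equilibrium. Chru\'sciel and Delay \cite[Theorem~1.1]{CD} proved that, near a non-degenerate static vacuum metric, every boundary potential which is small in $C^{k+2,\alpha}$ is realised by a locally unique static solution. Stationary metrics and other matter models are treated in \cite{CDK}, and Riemannian Einstein--Yang--Mills fields in \cite{deLima}.

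All these results come from the implicit function theorem, and we are not aware of an existence theorem for general potentials outside the weak-field regime. Numerical work indicates that solutions persist to strong fields \cite{Costa,HR}. On the other hand, explicit families with a point-like source turn back and degenerate \cite{HISW}.

The object of this paper is a construction for large data in space-time dimension four. We take $\Lambda=-3$ and look for fields
\begin{equation}\label{ansatz}
 \mathbf g=-V^2dt^2+g\,,\qquad F=d(U\,dt)
\end{equation}
on $\R\times M$, where $M$ is the open three-dimensional ball and $V>0$, $g$, $U$ do not depend on $t$. The Maxwell field is normalised as in \cite{CD}. Every static conformal structure on $\R\times S^2$ contains a metric $-dt^2+\gamma$. Our main result is the following, where $\rho$ is a defining function for $\partial M=S^2$.

\begin{theorem}\label{main}
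Let $\gamma$ be any smooth metric and $\hat U$ any smooth function on $S^2$. There exist $R>0$ and a smooth solution \eqref{ansatz} of the Einstein--Maxwell equations on $\R\times M$ such that
\[
 \min_M V=1
\]
and, in local coordinates near $\partial M$,
\begin{equation}\label{asympt}
 V=\rho^{-1}+O(\rho)\,,\quad g=\rho^{-2}(d\rho^2+R^2\gamma)+O(1)\,,\quad U=\hat U+O(\rho)\,.
\end{equation}
\end{theorem}

\begin{remark}
The constant $R$ is removed by rescaling $t$, so the conformal infinity is the prescribed one. For round $\gamma$ it is the usual anti-de Sitter conformal infinity. Since $U$ is a component of the one-form $U\,dt$, prescribing it requires a unit of time. Theorem~\ref{main} uses the proper time of the static observer at the bottom of the gravitational well, whereas \cite{CD} fixes $R$. The two choices agree for anti-de Sitter space-time. The ratio $\osc U/\min V$ does not depend on the unit of time. It is small for the solutions of \cite{CD}, and it is arbitrary in Theorem~\ref{main}.
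\end{remark}

With the other choice of unit we obtain:

\begin{theorem}\label{second}
For all $\gamma$ and $\hat U$ as above, at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a solution satisfying \eqref{asympt} with $R=1$.
\item[(ii)] For every $\epsilon>0$ there are $a\in(0,1)$ and a solution with $\min V=\epsilon a$ which satisfies \eqref{asympt} with $R=1$ and with $a\hat U$ in place of $\hat U$.
\end{enumerate}
There is a universal constant $c_0>0$ such that \textup{(i)} holds whenever the Gauss curvature $K$ of $\gamma$ is positive and $\osc\hat U\le c_0\sqrt{\min K}$.
\end{theorem}

Thus infinite redshift is the only possible obstruction when $R$ is fixed. The last statement requires no background solution and no bound on the derivatives of $\hat U$. We do not know whether (i) holds for all data. We make no claim of uniqueness and, unlike \cite{CD}, we do not treat higher dimensions or other topologies.

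The proofs are completed in Section~\ref{sec:constr}. Their core is a compactness theorem, Theorem~\ref{compact}, which is combined with the analytic continuation method of Dancer \cite{Dancer}. The strategy of continuing Einstein metrics by means of compactness goes back to Anderson \cite{And2}. A Liouville theorem for blow-up limits with flat conformal infinity plays a role similar to ours in the work of Chang and Ge \cite{ChangGe}. Other borrowed ideas are credited where they are used.

\section{Definitions, notations and conventions}

We write $C^{k,\alpha}_\delta=\rho^\delta C^{k,\alpha}$ for the weighted H\"older spaces of \cite{Lee}, with norms measured in a conformally compact metric, and $C^\infty_\delta=\bigcap_kC^{k,\alpha}_\delta$. Functions on $\partial M$ are extended to $\Mbar$ using a fixed collar and a fixed cut-off. Given a metric $\gamma$ on $S^2$ with Gauss curvature $K$, put
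\[
 V_\gamma=\rho^{-1}e^{K\rho^2/4}\,,\qquad g_\gamma=\rho^{-2}\big(d\rho^2+e^{-K\rho^2/2}\gamma\big)
\]
near $\partial M$, and glue this pair to a fixed one in the interior. These are the first terms of the Fefferman--Graham expansion, so $\fg_\gamma=V_\gamma^2dt^2+g_\gamma$ satisfies $|\Ric(\fg_\gamma)+3\fg_\gamma|=O(\rho^3)$.

Set $U=\sqrt2\,\phi$ and
\[
 \ell=d\log V\,,\qquad E=V^{-1}d\phi\,,\qquad L_\pm=\Delta\pm\langle\ell,d\,\cdot\,\rangle\,.
\]
The field equations \cite[Section~4]{CD} become
\begin{equation}\label{eq}
\left\{\begin{array}{l}
 \Delta V=(3+|E|^2)V\,,\\[2pt]
 \Ric+3g-V^{-1}\Hess V=|E|^2g-2E\otimes E\,,\\[2pt]
 L_-\phi=0\,.
\end{array}\right.
\end{equation}
A \emph{soliton with data} $(\gamma,\hat\phi)$ is a smooth solution $(g,V,\phi)$ of \eqref{eq} on $M$, with $V>0$, such that
\begin{equation}\label{class}
 g-g_\gamma\,,\quad \log(V/V_\gamma)\,,\quad \phi-\hat\phi\quad\in\ C^\infty_{1/2}\,.
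\end{equation}
Solitons are said to converge if their data converge smoothly and the fields \eqref{class} converge in $C^\infty_{1/2}$. Two solitons with the same data are \emph{equivalent} if they are related by a diffeomorphism of $M$ which extends continuously to the identity of $\partial M$. For $\lambda>0$, the triple $(g,\lambda V,\lambda\phi)$ is a soliton with data $(\lambda^{-2}\gamma,\lambda\hat\phi)$, after a rescaling of $\rho$.

We also use
\[
 v=\min V\,,\qquad u=1/V\,,\qquad \bar g=u^2g\,,\qquad P=V^2(1-|\ell|^2)\,,
\]
and we denote by $T$ the trace-free part of $V^{-1}\Hess V$. The metric $\bar g$ is the \emph{optical metric}. It extends continuously to $\Mbar$, and its Laplacian is $\bar\Delta=V^2L_-$. Norms, balls and derivatives without a bar refer to $g$.

The maximum principle gives $|\phi|\le\max|\hat\phi|$. Since $V$ has no local maximum, each set $\{V>s\}$ is connected.

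\section{The equations}

\subsection{Some identities}

Bochner's formula and \eqref{eq} give $L_+\log V=3+|E|^2$ and
\begin{align}
 \tfrac12L_+|\ell|^2&=|\nabla\ell|^2+|\ell|^4-3|\ell|^2+\langle\ell,d|E|^2\rangle+|E|^2|\ell|^2-2\langle E,\ell\rangle^2,\label{bochner}\\
 dP&=-2V^2\big(T(\ell,\cdot)+\tfrac13|E|^2\ell\big)\,,\label{dP}\\
 -\tfrac12L_-P&=V^2|T|^2+2\Hess\phi(\ell,d\phi)-2\langle\ell,d\phi\rangle^2+(1+\tfrac13|E|^2)|d\phi|^2.\label{LP}
\end{align}
In vacuum, \eqref{LP} is a classical identity, cf.\ \cite{BGH,Qing}. In dimension three the curvature is determined by $\Ric$, so commuting derivatives of $dV$ yields
\begin{equation}\label{codazzi}
\begin{split}
 \nabla_kT_{ij}-\nabla_iT_{kj}={}&2(\ell_iT_{kj}-\ell_kT_{ij})+g_{kj}T_{il}\ell^l-g_{ij}T_{kl}\ell^l\\
 &+\ell*E*E+E*\nabla E\,,
\end{split}
\end{equation}
where $*$ denotes contractions with constant coefficients. The left-hand side has injective symbol on trace-free symmetric tensors.

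For the optical metric one has $|du|_{\bar g}=|\ell|$ and, with $S=T+(P+\frac13|d\phi|^2)\bar g$,
\begin{equation}\label{optical}
 \bar\nabla^2u=-uS\,,\qquad \Ric(\bar g)=2S+2|E|^2g-2E\otimes E\,.
\end{equation}
On a surface $\Sigma$ with unit normal $\nu$ and mean curvature $H=\nabla_i\nu^i$, equations \eqref{eq} imply
\begin{equation}\label{ricnn}
 \Ric(\nu,\nu)=2|E^\top|^2-V^{-1}\Delta_\Sigma V-H\ell(\nu)\,.
\end{equation}

The next lemma is Raychaudhuri's equation. See \cite{Wylie,BF} for the associated comparison geometry.

\begin{lemma}\label{ray}
Let $r$ be a smooth function with $|dr|_{\bar g}=1$, let $\theta=L_+r$, and let $J$ be the $g$-area element of the level sets of $r$. Along the gradient lines of $r$ define $\eta$ by $d\eta=V^2dr$. Then
\[
 \frac{d\log J}{d\eta}=\theta\,,\qquad \frac{d\theta}{d\eta}\le-\frac{\theta^2}2\,.
\]
\end{lemma}

\begin{proof}
The level sets move with normal speed $V$, and $H=V\theta$. This gives the first formula. If $\mathrm{II}$ is their second fundamental form, the variation formula for $H$ and \eqref{ricnn} give $\partial_r(H/V)=-|\mathrm{II}|^2-2|E^\top|^2\le-H^2/2$.
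\end{proof}

Let $r_y$ be the optical distance in $\Mbar$ from a point $y\in\Mbar$. At a point $z\in M\setminus\{y\}$ the lemma implies, in Calabi's barrier sense,
\begin{equation}\label{lapcomp}
 L_+r_y\le2/\eta\,,\qquad \eta=\int V\,ds_g\,,
\end{equation}
where the integral is taken along a minimising curve from $y$ to $z$. If this curve meets $\partial M$, its last interior arc has $\eta=\infty$. Placing the vertex of the barrier far out on that arc, we see that \eqref{lapcomp} then holds with right-hand side zero.

\subsection{The modified equation}

We work with tensors on $S^1\times M$ which are invariant under the rotations and reflections of $S^1$, and put $\fg=V^2dt^2+g$. As in \cite{CD}, $(\div h)_\mu=-\nabla^\nu h_{\mu\nu}$, $\div^*$ is the adjoint of $\div$, and $\grav h=h-\frac12(\operatorname{Tr}h)\fg$. In dimension four $\grav^2=1$. The first two equations in \eqref{eq} say that
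\[
 \mathcal E:=\Ric(\fg)+3\fg-|E|^2(g-V^2dt^2)+2E\otimes E
\]
vanishes. The Bianchi identity shows that $\div\grav\mathcal E$ is a multiple of $(L_-\phi)\,d\phi$.

We need the following linear theory. At the reference metric, the operators
\[
 \Delta_L+6\ \text{ on two-tensors},\qquad \nabla^*\nabla-\Ric\ \text{ on one-forms},\qquad L_-\ \text{ on functions}
\]
are Fredholm of index zero from $C^{k+2,\alpha}_\delta$ to $C^{k,\alpha}_\delta$, for $\delta$ in $(0,3)$, $(-1,4)$ and $(0,1)$ respectively. Here $\Delta_L$ is the Lichnerowicz Laplacian. Within these ranges a solution decays as fast as its source. See \cite[Theorem~C, Propositions~D, E and~6.5]{Lee} and \cite[Theorem~3.3]{CD}. These facts persist for metrics in the class \eqref{class}: the coefficients change by terms which are small outside a compact set, and the decay improves by iteration.

For strong fields $\Ric(\fg)$ need not be negative, so the usual gauge may be degenerate. We therefore perturb it. Given a background $\tilde\fg$, a compactly supported function $\chi\ge0$ and a constant $\epsilon$, set
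\[
 \Omega=\div_{\tilde\fg}\big[(\grav_{\tilde\fg}+\epsilon\chi)(\fg-\tilde\fg)\big]\,,\qquad
 \mathcal P=\div(\grav+\epsilon\chi)\div^*.
\]
The modified equations are
\begin{equation}\label{modified}
 \mathcal E+(1+\epsilon\chi\grav)\div^*\Omega=0\,,\qquad L_-\phi=0\,.
\end{equation}
They are elliptic for small $\epsilon$. Applying $\div\grav$ shows that they imply $\mathcal P\Omega=0$.

\begin{lemma}\label{slice}
Let $\fg_0$ be the metric of a soliton. There are $\chi$ and arbitrarily small $\epsilon$ for which the operator $\mathcal P$ of $\fg_0$ is an isomorphism for all weights $\delta\in(0,3)$.

Let $\delta\in\{\frac14,\frac12\}$. Suppose that $\fg,\tilde\fg\in C^\infty_0$ are close to $\fg_0$ in $C^{5,\alpha}_0$, and that $\fg-\tilde\fg\in C^\infty_\delta$ is small in $C^{5,\alpha}_\delta$. Then there is a unique small vector field $\xi\in C^{3,\alpha}_\delta$ such that $(\exp\xi)^*\fg$ satisfies $\Omega=0$. It lies in $C^\infty_\delta$ and depends continuously on $\fg$ and $\tilde\fg$.
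\end{lemma}

\begin{proof}
For $\epsilon=0$ we have $\mathcal P=\frac12(\nabla^*\nabla-\Ric)$. This operator is formally self-adjoint, and its range is the annihilator of its finite-dimensional kernel $N$.

A decaying Killing field $X$ vanishes. Indeed, $\fg_0(X,\dot\sigma)$ is constant, hence zero, along every geodesic $\sigma$ which goes to infinity, and near the boundary this is the case for an open set of initial directions. So we can choose $\chi$ such that $\int\chi|\div^*X|^2$ is positive definite on $N$. This form is the compression of $d\mathcal P/d\epsilon$ to $N$. Hence $\mathcal P$ is invertible for small $\epsilon\ne0$.

The derivative of the gauge condition with respect to $\xi$ is $2\mathcal P$. The second statement follows from the implicit function theorem and elliptic regularity.
\end{proof}

\begin{lemma}\label{reg}
Every soliton is equivalent to one with $\fg-\fg_\gamma\in C^\infty_\tau$ for all $\tau<3$. For this representative $\bar g$ and $\phi$ are $C^{2,\alpha}$ and $u$ is $C^{3,\alpha}$ on $\Mbar$, the boundary is totally geodesic for $\bar g$, and
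\[
 |T|=O(\rho^\tau)\,,\qquad |E|=O(\rho^2)\,,\qquad P|_{\partial M}=K\,.
\]
\end{lemma}

\begin{proof}
We follow an idea of \cite{CDLS}. Let $\tilde\fg$ equal $\fg$ on a large compact set and $\fg_\gamma$ near infinity, so that $\fg-\tilde\fg$ is small with weight $\frac14$. By Lemma~\ref{slice} we may assume $\Omega=0$.

The equation $L_-\phi=0$ gives $\phi-\hat\phi\in C^\infty_\beta$ for all $\beta<1$, and therefore $|E|^2=O(\rho^3)$. Near infinity $h=\fg-\fg_\gamma$ then satisfies $(\Delta_L+6)h=O(\rho^3)+Q(h)$, with $Q$ at least quadratic in $h$ and its derivatives. Iterating, we obtain $h\in C^\infty_\tau$ for all $\tau<3$.

The statements on $\bar g$, $u$, $T$ and $P$ now follow from the form of $\fg_\gamma$. Those on $\phi$ and $E$ follow from Schauder theory for $\bar\Delta\phi=0$.
\end{proof}

\subsection{The space of solutions}\label{sec:space}

Fix smooth functions $f,\hat\phi$ on $S^2$ and a number $\lambda>0$, and let $\gamma_0$ be the unit round metric. Consider the analytic path of data
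\begin{equation}\label{path}
 (\gamma_a,\,a\hat\phi)\,,\qquad \gamma_a=e^{2\tanh(\lambda a)f}\gamma_0\,,\qquad a\in\R\,.
\end{equation}
Let $\mathcal M$ be the set of pairs consisting of $a$ and an equivalence class of solitons with data \eqref{path}, endowed with the quotient topology. Call a point of $\mathcal M$ \emph{regular} if every solution in $C^\infty_{1/2}$ of the linearisation of \eqref{eq} is a Lie derivative along a vector field in $C^\infty_{1/2}$.

\begin{proposition}\label{local}
The space $\mathcal M$ is Hausdorff. Each of its points has a neighbourhood homeomorphic, with $a$ preserved, to the zero set of a real analytic map $(a,y)\mapsto G(a,y)$ from an open subset of $\R\times\R^m$ to $\R^m$, for some $m\ge0$. The regular points correspond to the zeros at which $\det\partial_yG\ne0$.
\end{proposition}

\begin{proof}
We first examine an equivalence $\Psi$ between two solitons. It preserves $V$, the gradient lines of $V$, and their end points on $\partial M$. By \eqref{class}, $u=\rho+O(\rho^{3/2})$, and the gradient line through $(\rho,x)$ ends at $x+O(\rho^{3/2})$. Hence $d(p,\Psi p)\le C\rho^{1/2}$, uniformly over convergent sequences of solitons. Since $\Psi$ is an isometry, interpolation and the elliptic estimate for the Killing operator show that $\Psi=\exp\xi$ near infinity, with $\xi$ bounded in $C^\infty_{1/2}$.

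This has three consequences. First, such diffeomorphisms act continuously, so the quotient map is open. Second, equivalences between two convergent sequences of solitons subconverge to an equivalence of the limits, so $\mathcal M$ is Hausdorff. Third, if both sequences have the same limit, the equivalences converge to the identity, with $\xi\to0$ in $C^\infty_{1/4}$. For the last point, note that by Lemma~\ref{reg} each boundary point is the end of exactly one gradient line. A self-equivalence is therefore the identity near infinity, and so everywhere.

Now fix a soliton $(\fg_0,\phi_0)$ with parameter $a_0$, choose $\chi$ and $\epsilon$ by Lemma~\ref{slice}, and put
\[
 \tilde\fg=\fg_0+\fg_{\gamma_a}-\fg_{\gamma_{a_0}}\,,\qquad \fg=\tilde\fg+h\,,\qquad \phi=\phi_0+(a-a_0)\hat\phi+\psi\,.
\]
The left-hand sides of \eqref{modified} define a real analytic map $\mathcal F(a,h,\psi)$ from a neighbourhood of $(a_0,0,0)$ in $\R\times C^{2,\alpha}_{1/2}$ to $C^{0,\alpha}_{1/2}$. Its derivative in $(h,\psi)$ at that point differs from $(\frac12\Delta_L+3)\oplus L_-$ by a compact operator and by one of norm $O(\epsilon)$. It is therefore Fredholm of index zero.

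Zeros of $\mathcal F$ near $(a_0,0,0)$ lie in $C^\infty_{1/2}$. They satisfy $\mathcal P\Omega=0$, hence $\Omega=0$, and so they are solitons. The resulting map to $\mathcal M$ is continuous by elliptic regularity, and open by Lemma~\ref{slice}. It is injective near $(a_0,0,0)$ by the third consequence above and the uniqueness in Lemma~\ref{slice} for $\delta=\frac14$.

At any of these zeros, the linearised Bianchi identity shows that an element of $\ker D_{(h,\psi)}\mathcal F$ solves both the linearised gauge condition and the linearisation of \eqref{eq}. Conversely, every solution of the linearisation of \eqref{eq} is brought to this gauge by a unique Lie derivative. So the regular points are those at which $D_{(h,\psi)}\mathcal F$ is invertible. The Lyapunov--Schmidt reduction concludes the proof.
\end{proof}

\section{A priori estimates}

This section is devoted to the following result.

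\begin{theorem}\label{compact}
Consider solitons with data $(\gamma_j,\hat\phi_j)$, where $\gamma_j$ converges smoothly and $\hat\phi_j/v_j$ is bounded in $C^\infty(S^2)$. Then $v_j$ is bounded above and away from zero, and a subsequence converges, up to equivalence, to a soliton.
\end{theorem}

\subsection{An interior estimate}

\begin{proposition}\label{interior}
If a soliton satisfies $|\phi|\le Av$, then for all $k\ge0$
\[
 |\nabla^k\Riem|+|\nabla^k\ell|\le C\,,\qquad |\nabla^k\phi|\le Cv\,,\qquad |\nabla^kE|\le Cv/V\,,
\]
where $C$ depends only on $A$ and $k$.
\end{proposition}

\begin{proof}
We rescale so that $v=1$.

\emph{Step 1: reduction to a bound on $Q=(|\ell|^2+|E|^2)^{1/2}$.} The metric $\hat g=V^2g$ satisfies
\[
 \Ric(\hat g)=2\ell\otimes\ell-2E\otimes E-6g\,,\qquad \Delta_{\hat g}=V^{-2}L_+\,.
\]
Suppose that $Q$ is bounded on $B_1(p)$. Divide $V$ and $\phi$ by $V(p)$, and subtract a constant from $\phi$. Then $\hat g$ has bounded Ricci curvature, hence bounded curvature. Pull back by the exponential map and introduce harmonic coordinates. In these, the equations for $(\hat g,\log V,\phi)$ form an elliptic system, and all derivatives of $\Riem$, $\ell$ and $E$ are bounded near $p$. The same is true if $\Lambda$ is scaled towards zero. The bounds on $\phi$ and $E$ in the statement then follow from the linear equation $L_-\phi=0$.

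\emph{Step 2: small oscillation.} There are universal constants $\epsilon_0,C$ with the following property: if $s\le1$ and $|\phi-\mathrm{const}|\le\epsilon_0V$ on $B_s(p)$, then $Q(p)\le C/s$. (For the vacuum case see \cite{And1}.)

If not, take counterexamples with $\epsilon_0\to0$ and $sQ(p)\to\infty$. Let $q$ maximise $(s-d(p,\cdot))\,Q$, and rescale $g$ so that $Q(q)=1$. Then $Q\le1+o(1)$ on $B_1(q)$, and $\Lambda\to0$. By Step~1 the pull-backs to a small ball in $T_qM$ subconverge smoothly. In the limit $E=0$, and $|\ell|\le1$ with equality at the centre. But \eqref{bochner} with $\Lambda=0$ gives $\frac12L_+|\ell|^2\ge|\ell|^4$, a contradiction.

\emph{Step 3: a Harnack inequality.} Put $V_1=\max(1,A/\epsilon_0)$. We claim that $V\le C$ within a distance $d_0$ of the set $\{V\le V_1\}$, where $C$ and $d_0>0$ depend only on $A$.

The function $h=e^\phi/V$ satisfies $h\le e^A$. Since $V\ge1$,
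\[
 L_+h=h\big(|d\phi|^2+|\ell|^2-|E|^2-3\big)\ge-3e^A.
\]
Let $V_2=2e^{2A}V_1$ and $m=e^A/V_2$. Then $h\ge2m$ where $V\le V_1$, and $h\le m$ where $V\ge V_2$.

Let $y$ be at distance $d\in(0,1]$ from $\{V\le V_1\}$, the distance being attained at $x$. By Step~2, $|\ell|\le C/d$ on $B_{d/2}(y)$. Hence $V\ge cV(y)$ on this ball, with $c$ universal. We may assume $cV(y)>V_2$. Every curve from $y$ to $\{V\le V_2\}$ then has $\eta\ge cV(y)d/2$, so on that set \eqref{lapcomp} gives
\[
 L_+r_y\le b:=1+\frac4{cV(y)d}\,.
\]
Put $\mu=2bV_2^2$ and $\psi=5e^A(1-e^{-\mu r_y})$. On the compact set $\{V\le V_2,\ r_y\le1/\mu\}$ we have $|dr_y|\ge1/V_2$, and therefore
\[
 L_+\psi\le-5e^{A-1}\mu b<-3e^A.
\]
Moreover $\psi\ge e^A$ where $r_y\ge1/\mu$. By the maximum principle $h\le m+\psi$ everywhere. At $x$ we have $r_y\le d$, so
\[
 m\le5e^A\mu d=10e^AV_2^2\Big(d+\frac4{cV(y)}\Big)\,.
\]
This bounds $V(y)$ as soon as $d\le d_0:=m/(20e^AV_2^2)$.

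\emph{Step 4: H\"older continuity.} If $y$ is further than $d_0/2$ from $\{V\le V_1\}$, Step~2 bounds $Q(y)$. Otherwise $1\le V\le C$ on $B_{d_0/2}(y)$.

By Lemma~\ref{ray}, $J/\eta^2$ is non-increasing along minimising optical geodesics issuing from a point. In the ball under consideration $\eta$ is comparable to $r$, and $J$ is comparable to the optical polar Jacobian $\bar J$. Hence
\[
 \bar J(r')/r'^2\le C\bar J(r)/r^2\qquad\text{for } r\le r'.
\]
This inequality is the only input in the usual proofs of volume doubling and of the scale-invariant Poincar\'e inequality. Both therefore hold for all optical balls inside a ball of definite size around $y$. They imply Moser's H\"older estimate for $\bar g$-harmonic functions; see \cite[Chapter~5]{SC} for these implications.

Since $\bar\Delta\phi=0$ and $|\phi|\le A$, we get $|\phi-\phi(y)|\le\epsilon_0$ on a ball whose radius depends only on $A$. Step~2 now bounds $Q(y)$.
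\end{proof}

\begin{corollary}\label{cor}
If $|\phi|\le Av$, there are positive constants $c,C,\kappa$, depending only on $A$, such that:
\begin{enumerate}
\item[(a)] every $p\in M$ is within distance one of a point where $V\ge e^cV(p)$, and the optical distance from $p$ to $\partial M$ is at most $C/V(p)$;
\item[(b)] $P\ge\min K-Cv^2$;
\item[(c)] $|\ell|^2+|E|^2\le3+C(v/V)^\kappa$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $\Delta\log V+|\ell|^2\ge3$. So at $p$ either $|\ell|\ge1$, or $\Hess\log V$ has an eigenvalue at least $2/3$. Taylor's formula along a suitable geodesic gives the first claim. Iterating it and summing a geometric series gives the second.

(b) Bochner's formula and Proposition~\ref{interior} give
\[
 \tfrac12L_-|d\phi|^2\ge|\Hess\phi|^2-C|d\phi|^2\,,\qquad \tfrac12L_-\phi^2=|d\phi|^2.
\]
By \eqref{LP}, the function $-P+|d\phi|^2+C'\phi^2$ is $L_-$-subharmonic for $C'$ large. By Lemma~\ref{reg} its boundary value is $-K+C'\hat\phi^2$.

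(c) By \eqref{bochner}, $\frac12L_+|\ell|^2\ge|\ell|^4-3|\ell|^2-C(v/V)^2$. Choose $\kappa\le2$ with $\kappa|\ell|^2\le3$, so that $L_+V^{-\kappa}\le0$. For $C'$ large, the function $|\ell|^2-3-C'(v/V)^\kappa$ then has no positive maximum, and it tends to $-2$ at infinity. Finally, $|E|\le Cv/V$.
\end{proof}

\subsection{An upper bound for the minimum of the lapse}

The next lemma is a static form of the time delay theorem of Gao and Wald \cite{GW}. Its proof follows the null splitting argument of \cite{Galloway}.

\begin{lemma}\label{delay}
For any soliton, the optical distance in $\Mbar$ between two boundary points equals their $\gamma$-distance.
\end{lemma}

\begin{proof}
Suppose that a minimising curve of length $l$ joins $y,y'\in\partial M$ and otherwise lies in $M$. By \eqref{lapcomp}, $r_y+r_{y'}$ is $L_+$-superharmonic. It attains its minimum $l$ in $M$, so $r_y+r_{y'}\equiv l$. The triangle inequality then shows that $l$ is the diameter of $\Mbar$.

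Consequently, minimising curves between boundary points whose distance is less than the diameter stay in $\partial M$, and the lemma holds for such pairs. The only case left is that of a pair $y,y'$ as above. There $r_y(q)<l$ for all boundary points $q\ne y'$, and we let $q\to y'$.
\end{proof}

From now on we consider the sequence of Theorem~\ref{compact}. We often omit the index $j$, and constants are independent of $j$. The hypothesis $|\phi|\le Av$ holds by the maximum principle.

By Lemma~\ref{delay}, the inclusion $S^2\subset\R^3$ extends to a map $\Mbar\to\R^3$ which is uniformly Lipschitz for $\bar g$. By Brouwer's theorem this map has a zero, which must lie at optical distance at least $1/C$ from $\partial M$. Corollary~\ref{cor}(a) gives
\begin{equation}\label{vupper}
 v\le C\,.
\end{equation}
In particular $\hat\phi_j$ is bounded in $C^\infty$.

\subsection{An estimate near the conformal boundary}

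Define
\[
 \Theta=\max\big\{1,\ \sup V|T|^{2/5},\ \sup V|E|^{2/3}\big\}\,.
\]
By Lemma~\ref{reg} the suprema are finite and attained. Throughout this subsection we divide $V$ and $\phi$ by $\Theta$. The data become $(\Theta^2\gamma,\hat\phi/\Theta)$, and
\begin{equation}\label{scaled}
 |T|\le u^{5/2},\quad |E|\le u^{3/2},\quad |\nabla^k\phi|\le C_k\Theta^{-1},\quad P\ge-C\Theta^{-2}.
\end{equation}

\begin{lemma}\label{collar}
There is $u_0>0$, independent of $j$, with the following property. The set $\{u<u_0\}\subset\Mbar$ has coordinates $(u,x')\in[0,u_0)\times S^2$, which are $C^1$ up to the boundary, smooth in $M$, and the identity on $\partial M$, in which
\[
 \bar g=du^2+\Theta^2\gamma+O(u)\,,\qquad \phi=\Theta^{-1}\big(\hat\phi+O(u)\big)\,,\qquad P=\Theta^{-2}K+O(u^{1/2})\,.
\]
Here tensors are measured with $du^2+\Theta^2\gamma$. The first two error terms keep their size under any number of derivatives along $u$ times unit coordinate vector fields.
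\end{lemma}

\begin{proof}
Let $Z=\bar\nabla u/|du|^2_{\bar g}$. By \eqref{dP} and \eqref{scaled}, $|Z(P)|\le Cu^{-1/2}$. So $P=\Theta^{-2}K+O(u^{1/2})$ along the flow lines of $Z$ which start at $\partial M$. As $|du|_{\bar g}^2=1-u^2P$, these lines exist up to a uniform time $u_0$. They sweep out an open and closed subset of the connected set $\{u<u_0\}$, hence all of it. Let $x$ be the projection to $\partial M$ along them. We view $x$ as a map to the Euclidean sphere of radius $\Theta$.

Interpolating between \eqref{scaled} and Proposition~\ref{interior} gives $|\nabla^kT|+|\nabla^k(E\otimes E)|\le C_ku^{9/4}$. With \eqref{dP} this shows $|\bar\nabla^kS|_{\bar g}\le C_ku^{-k}$. So by \eqref{optical},
\[
 |\bar\nabla^k\Riem(\bar g)|_{\bar g}\le C_ku^{-k},\qquad |\bar\nabla^{k+2}u|_{\bar g}\le C_ku^{1-k}.
\]
In particular $|\bar\nabla Z|_{\bar g}\le Cu$ and $|\bar\nabla^2Z|_{\bar g}\le C$. The first bound gives $\bar g=du^2+\Theta^2\gamma+O(u^2)$ in the coordinates $(u,x)$. The injectivity radius of $g$ is therefore bounded below in the collar. Differentiating $Z(x)=0$ twice and integrating from the totally geodesic boundary gives $|\bar\nabla^2x|_{\bar g}\le C$.

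It remains to smooth $x$. Cover the collar, with bounded multiplicity, by $g$-balls of a fixed small radius. On each ball replace $x$ by its first-order Taylor polynomial in $\bar g$-normal coordinates. Glue these by a partition of unity with bounded $g$-derivatives, and project radially to the sphere. The resulting map $x'$ satisfies
\[
 |x'-x|\le Cu^2,\quad |\bar\nabla(x'-x)|_{\bar g}\le Cu\,,\quad |\bar\nabla^kx'|_{\bar g}\le C_ku^{2-k}\quad(k\ge2)\,.
\]
After $u_0$ is decreased, $(u,x')$ is a proper local diffeomorphism, hence a diffeomorphism, and the claims on $\bar g$ and $P$ follow.

Finally, $\bar\Delta(\hat\phi\circ x)$ is bounded, and $\bar\Delta(u-u^2)\le-1$ for small $u$. The maximum principle gives $|\Theta\phi-\hat\phi\circ x|\le Cu$, and interior estimates give the bounds on derivatives.
\end{proof}

Lemma~\ref{collar} inside the collar, and \eqref{scaled} outside it, yield
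\begin{equation}\label{Ebound}
 |\nabla^kE|\le C_k\Theta^{-1}u^2\quad\text{on } M\,.
\end{equation}

The next lemma excludes nonlinear blow-up limits at the boundary.

\begin{lemma}\label{liouville}
Suppose that $\Theta_j\to\infty$, and that $u(p_j)$ stays in a compact subset of $(0,\infty)$. Then $|T(p_j)|\to0$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor}(a), $p_j$ lies at bounded distance from $\{u=u_0/2\}$. By Proposition~\ref{interior} and Lemma~\ref{collar}, we can therefore pass to a smooth pointed limit. It is connected, and it contains a collar $(0,u_0)\times\R^2$ on which $\bar g=du^2+|dx|^2+O(u)$. By \eqref{scaled} the limit is vacuum and $P\ge0$, that is, $|\ell|\le1$. Also $P=O(u^{1/2})$. Since $L_-P=-2V^2|T|^2$, the strong maximum principle reduces the lemma to showing that $P$ vanishes on an open set.

Let $y_j\in\partial M$ be the origin of the limiting boundary coordinates, and let $t_j=\Theta_j^{1/2}$. Let $y_j^1,y_j^2$ be the boundary points at distance $t_j$ from $y_j$ in the two coordinate directions. The functions $t_j-r_{y_j^i}$ subconverge to functions $b_1,b_2$ which are $1$-Lipschitz for $\bar g$. By Lemma~\ref{delay}, $b_i=x^i$ on $\R^2=\{u=0\}$. Let $Y$ be the vector field dual to $db_1\wedge db_2$. Then $|Y|_{\bar g}\le1$, and for Lipschitz functions $\varphi$ with compact support in $[0,u_0)\times\R^2$, Stokes' theorem gives
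\begin{equation}\label{calib}
 \int d\varphi(Y)\,d\mu_{\bar g}=-\int_{\R^2}\varphi\,.
\end{equation}

Let $r$ be the optical distance to $\R^2$. We claim that, in the sense of distributions on a smaller collar,
\begin{equation}\label{super}
 \bar\Delta r\le-uP\,.
\end{equation}
Let $r_\epsilon$ be the optical distance to $\{u=\epsilon\}$, considered on $\{u>\epsilon\}$, and let $\theta=L_+r_\epsilon$. On the initial surface $H=-2+O(\epsilon^{5/2})$, so there $-2/\theta=V+O(\epsilon^{3/2})$. Along minimising geodesics Lemma~\ref{ray} gives $d(-2/\theta)/d\eta\le-1$, while $dV/d\eta=-du/dr_\epsilon\ge-1$. Hence $\theta\le-2/(V+C\epsilon^{3/2})$, and
\[
 \bar\Delta r_\epsilon=V^2\big(\theta-2\langle\ell,dr_\epsilon\rangle\big)\le-2V(1-|\ell|)+o(1)\le-uP+o(1)\,.
\]
As $r_\epsilon$ is locally semiconcave, this holds distributionally. Letting $\epsilon\to0$ proves \eqref{super}.

For $\varphi\ge0$, test \eqref{super} against $\varphi\min(r/\epsilon,1)$, let $\epsilon\to0$, and use \eqref{calib}. This gives
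\[
 \int\varphi\,uP\,d\mu_{\bar g}\le\int d\varphi(\bar\nabla r-Y)\,d\mu_{\bar g}\,.
\]
Choose $\varphi=(\zeta-r)_+$, where $\zeta=\zeta(x)$ has compact support and takes values in $[0,r_0]$, with $r_0$ small and fixed. Since $1-dr(Y)\ge\frac12|\bar\nabla r-Y|_{\bar g}^2$, we find
\[
 \int(\zeta-r)_+\,uP\,d\mu_{\bar g}\le\frac12\int_{\{r<\zeta\}}|d\zeta|_{\bar g}^2\,d\mu_{\bar g}\le C\int_{\R^2}|d\zeta|^2.
\]
Using logarithmic cut-offs we can let $\zeta$ tend to $r_0$ while the right-hand side tends to zero. Thus $P=0$ on $\{r<r_0\}$.
\end{proof}

\begin{proposition}\label{theta}
The sequence $\Theta_j$ is bounded.
\end{proposition}

\begin{proof}
Suppose that $\Theta_j\to\infty$ along a subsequence. By \eqref{scaled} and \eqref{Ebound}, $|E|\le C\Theta^{-1}\min(u,u^2)<u^{3/2}$ for large $j$. So there are points $p_j$ at which $|T|=u^{5/2}$. The numbers $u_j=u(p_j)$ are bounded because $T$ is, and Lemma~\ref{liouville} forces $u_j\to0$.

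Dilate the coordinates of Lemma~\ref{collar} by $1/u_j$ about the foot point $y_j$ of $p_j$, and put $z=u/u_j$. The metrics converge to the hyperbolic metric $z^{-2}(dz^2+|dx|^2)$, and $\ell\to-dz/z$. By \eqref{codazzi}, \eqref{scaled} and \eqref{Ebound}, the tensors $u_j^{-5/2}T$ subconverge smoothly to a trace-free tensor $T'\not\equiv0$. It satisfies $|T'|\le z^{5/2}$, and it solves \eqref{codazzi} with $E=0$.

By Lemma~\ref{collar} and \eqref{dP}, the functions $u_j^{-1/2}\big(P-\Theta^{-2}K(y_j)\big)$ subconverge to a function $P'$ with
\[
 |P'|\le Cz^{1/2},\qquad dP'=-2z^{-2}\,T'(\ell,\cdot)\,.
\]
The right-hand side of \eqref{LP} is $O(u_j^2)$ on compact sets, so $P'$ is harmonic for the Euclidean metric of the half-space. It vanishes on the boundary and grows sublinearly, hence $P'=0$. Therefore $T'(\ell,\cdot)=0$.

Contracting \eqref{codazzi} with $\ell^k$ and using $\nabla\ell=g-\ell\otimes\ell$, we obtain $\nabla_\ell T'=-3T'$. So $|T'|$ is proportional to $z^3$ on vertical lines. As $|T'|\le z^{5/2}$ for all $z>0$, it follows that $T'=0$, a contradiction.
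\end{proof}

\subsection{A lower bound for the lapse}

We undo the rescaling by $\Theta$. By Proposition~\ref{theta}, Lemma~\ref{collar} now holds with $\Theta$ replaced by $1$ and a smaller $u_0$. In particular, a fixed level set $\Sigma_0=\{V=V_0\}$ is a sphere parallel to the boundary, whose area is at most a constant $A_0$.

\begin{proposition}\label{vlower}
The sequence $v_j$ is bounded away from zero.
\end{proposition}

\begin{proof}
Let $\Sigma$ be an immersed sphere in $M$. The Gauss equation and \eqref{ricnn} express its curvature as
\[
 K_\Sigma=-3+|E|^2-2|E^\top|^2+V^{-1}\Delta_\Sigma V+H\ell(\nu)+\tfrac12(H^2-|\mathrm{II}|^2)\,.
\]
Now $\int V^{-1}\Delta_\Sigma V=\int|\ell^\top|^2$, $H\ell(\nu)\le\ell(\nu)^2+H^2/4$ and $|\mathrm{II}|^2\ge H^2/2$. The Gauss--Bonnet theorem therefore gives
\begin{equation}\label{willmore}
 4\pi\le\int_\Sigma\Big(|\ell|^2+|E|^2-3+\tfrac12H^2\Big)\,.
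\end{equation}

Fix a small $\epsilon>0$, and define $s_0$ by $(s_0/V_0)^\epsilon=\frac12$. Suppose that $v<s_0/2$, and let $s\in[s_0/2,s_0]$ be a regular value of $V$. On $\{V>s\}$ consider the metric
\[
 g'=\omega^{-2}g\,,\qquad \omega=1-(s/V)^\epsilon\,.
\]
Near both $\{V=s\}$ and $\partial M$ the level sets of $V$ are strictly convex for $g'$. Removing thin collars thus leaves a compact connected manifold $N$ with strictly convex boundary. The sphere $\Sigma_0$ separates the inner boundary of $N$ from the outer one, so it is not null-homotopic. Its $g'$-area is at most $4A_0$.

By the theorem of Meeks and Yau \cite{MY}, a compact convex three-manifold with $\pi_2\ne0$ contains an immersed minimal sphere which has least area among all homotopically non-trivial spheres. Let $\Sigma$ be this sphere for $(N,g')$. Its $g'$-area, and hence its $g$-area, is at most $4A_0$. Minimality for $g'$ gives $|H|\le2|d\omega|/\omega\le2\epsilon|\ell|/\omega$, so $\int_\Sigma H^2\le C\epsilon^2A_0$. From \eqref{willmore} and Corollary~\ref{cor}(c),
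\[
 4\pi\le CA_0\big((v/s_0)^\kappa+\epsilon^2\big)\,,
\]
with $C$ independent of $\epsilon$. Choosing $\epsilon$ with $CA_0\epsilon^2\le2\pi$ gives a lower bound for $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
The bounds on $v_j$ are \eqref{vupper} and Proposition~\ref{vlower}. By Corollary~\ref{cor}(a), the region $\{u\ge u_0/2\}$ has bounded diameter. All derivatives of the curvature and of the fields are bounded, and the collar is not collapsed. So a subsequence converges in the smooth Cheeger--Gromov sense on $\{u\ge u_0/4\}$. On the collar, the coordinates of Lemma~\ref{collar}, with $\rho=u$, make the fields \eqref{class} bounded in $C^\infty_1$. They therefore subconverge in $C^\infty_{1/2}$.

Patching the two identifications along their overlap, we obtain convergence on a fixed compact manifold with boundary. This manifold is $C^1$-diffeomorphic, hence smoothly diffeomorphic, to $\Mbar$ relative to the boundary. The identifications are the identity on $\partial M$, so they are equivalences.
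\end{proof}

\section{The construction}\label{sec:constr}

The starting point of the continuation is the known uniqueness of anti-de Sitter space-time. We recall Qing's argument \cite{Qing}, to check that it applies with our regularity.

\begin{lemma}\label{ads}
Up to equivalence, anti-de Sitter space-time is the only soliton with data $(\gamma_0,0)$. It is a regular point of $\mathcal M$.
\end{lemma}

\begin{proof}
The maximum principle gives $\phi=0$ and then, by \eqref{LP}, $P\ge1$. The metric $g^*=(1+V)^{-2}g$ is $C^{2,\alpha}$ on $\Mbar$ and has scalar curvature $6(P-1)\ge0$. Its boundary is the unit round sphere, with mean curvature $2$.

Suppose that $P\not\equiv1$. Then the scalar-flat metric conformal to $g^*$ with the same boundary metric has mean curvature greater than $2$, by Hopf's lemma. Attaching the exterior of the Euclidean unit ball, we obtain a manifold of zero mass. This contradicts Miao's theorem \cite[Theorem~1]{Miao}, by which non-negative scalar curvature together with such a strict jump of the mean curvature forces positive mass.

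So $P\equiv1$ and $T=0$. Thus $g$ is hyperbolic and $V$ is the hyperbolic cosine of the distance to a point. The isometry with the standard model extends to an isometry of the boundary spheres, and composing with an element of $O(3)$ makes it an equivalence.

At this solution we may take $\epsilon=0$ in \eqref{modified}. The linearisation is then $(\frac12\Delta_L+3)\oplus L_-$, which is invertible by \cite[Theorems~A and~C]{Lee} and \cite[Theorem~3.3]{CD}.
\end{proof}

\begin{proposition}\label{branch}
For every path \eqref{path} there is a connected subset of $\mathcal M\cap\{a\ge0\}$ which contains anti-de Sitter space-time and on which $a/v$ is unbounded.
\end{proposition}

\begin{proof}
We adapt the argument of \cite{Dancer}. Let $\mathcal G$ be the closure of the set of regular points of $\mathcal M$. Near a regular point, $\mathcal G$ is an arc parametrised by $a$.

Near any other point $p\in\mathcal G$, complexify the map $G$ of Proposition~\ref{local}. The irreducible components of $\{G=0\}$ on which $\det\partial_yG$ does not vanish identically are complex curves. There are finitely many of them, and near $p$ they meet $\{\det\partial_yG=0\}$, and each other, only at $p$. Their real points make up $\mathcal G$ near $p$. A component which is not invariant under complex conjugation has no real point other than $p$. On an invariant component, conjugation lifts to an antiholomorphic involution of the normalising disc, whose fixed set is an arc through the centre. Such a component contributes two half-arcs ending at $p$.

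Thus $\mathcal G$ is a locally finite graph in which every vertex has even valence. By Lemma~\ref{ads}, the graph $\mathcal G\cap\{a\ge0\}$ has exactly one vertex of odd valence, namely anti-de Sitter space-time. Let $\mathcal C$ be the component containing it. A finite graph has an even number of vertices of odd valence, so the closed set $\mathcal C$ is not sequentially compact.

If $a/v$ were bounded on $\mathcal C$, Theorem~\ref{compact} would apply to every sequence in $\mathcal C$, since the metrics $\gamma_a$ lie in a compact family. It would bound $v$, hence $a$, and would provide a convergent subsequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By uniformisation, and because diffeomorphisms of $S^2$ extend to the ball, we may assume $\gamma=e^{2f}\gamma_0$. Let $\hat\phi=\hat U/\sqrt2$.

Apply Proposition~\ref{branch} with $\lambda=j$. The function $a/v$ is continuous and vanishes at anti-de Sitter space-time, so it takes the value $1$. We obtain solitons with data
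\[
 \big(e^{2\tanh(jv_j)f}\gamma_0\,,\ v_j\hat\phi\big)\,,\qquad \min V_j=v_j\,.
\]
By Theorem~\ref{compact} a subsequence converges, with $v_j\to R\in(0,\infty)$. Then $\tanh(jv_j)\to1$, so the limit has data $(\gamma,R\hat\phi)$ and $\min V=R$. Dividing $V$ and $\phi$ by $R$ gives a soliton with data $(R^2\gamma,\hat\phi)$ and $\min V=1$. The expansions \eqref{asympt} follow from Lemma~\ref{reg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Fix $\epsilon>0$. On the set given by Proposition~\ref{branch}, the function $\max(a,\epsilon a/v)$ takes the value $1$. Choose such a point for each $\lambda=j$. Theorem~\ref{compact} applies to these solitons, and it keeps $a_j=\min(1,v_j/\epsilon)$ away from zero. In the limit we obtain a soliton with data $(\gamma,a\hat\phi)$, where either $a=1$, or $0<a<1$ and $v=\epsilon a$. This proves the alternative.

For the last statement, a constant $\hat U$ is covered by Theorem~\ref{main} after rescaling. Otherwise add a constant to $\hat U$ so that $\max|\hat\phi|=\osc\hat U/(2\sqrt2)$, and take $\epsilon$ equal to this number. A solution as in (ii) satisfies $|\phi|\le v<\epsilon$. At a minimum point of $V$ we have $P=v^2$. Corollary~\ref{cor}(b) with $A=1$ then gives
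\[
 \min K\le(1+C)v^2<(1+C)(\osc\hat U)^2/8\,,
\]
with $C$ universal. So (ii) is impossible if $\osc\hat U\le c_0\sqrt{\min K}$, where $c_0^2=8/(1+C)$.
\end{proof}

\end{document}
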